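\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\HH}{\mathbb H}
\newcommand{\He}{\mathbb H^{\mathrm{exp}}}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Formal degrees for graded Hecke algebras]{A closed formula for formal degrees of discrete series for graded Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
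\maketitle

\begin{abstract}
We prove a closed formula for the formal degree of any discrete series of a graded Hecke algebra, for every finite Coxeter group and all real parameters. The formula is a sum over elliptic elements, weighted by their eigenvalues and their numbers of shortest reflection factorizations. It evaluates the point masses of the Heckman--Opdam Plancherel measure for Yang's system of particles, including those at singular points. We list the twenty formal degrees in type $H_4$.
\end{abstract}

\section{Introduction}

\subsection{}
The graded Hecke algebra $\HH$ of a finite reflection group $W$ \cite{Lu} governs Yang's system of particles with delta interactions. Heckman and Opdam \cite{HO} expressed the Plancherel measure of this system in terms of point masses attached to $W$ and its parabolic subgroups. Those masses are formal degrees of discrete series of graded Hecke algebras. They evaluated the masses at regular spectral parameters. At a singular parameter the mass appears as an iterated residue, and its evaluation in general was left open.

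For Weyl groups, the corresponding problem for affine Hecke algebras has been solved by Reeder, Opdam, Opdam--Solleveld, Ciubotaru--Kato--Kato and Ciubotaru--Opdam \cite{Re,Op2,OS,CKK,CO}. The uniform expression available there is a sum over parahoric subalgebras, which comes from the Euler--Poincar\'e function \cite{SS} and so requires an affine Dynkin diagram. No such diagram exists in non-crystallographic types. In those types the discrete series have been classified by Kriloff, Kriloff--Ram and Chan--Huang \cite{Kr,KR,CH}. As far as we know, the formal degrees at the singular central characters of type $H_4$ have not been determined, and no formula covering all $W$ was available.

This paper gives such a formula. The proof uses no classification, and the formula appears to be new for Weyl groups too.

\subsection{}
Let $W$ have rank $n$, normalize the roots by $(\alpha,\alpha)=2$, and let $k$ be a real parameter function. For $w\in W$, put $r=r(w)=\operatorname{rank}(1-w)$, and write the eigenvalues of $w$ other than $1$ as
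\[ e^{2\pi i\xi_1(w)},\ldots,e^{2\pi i\xi_r(w)},\qquad 0<\xi_j(w)<1 .\]
The shortest factorizations of $w$ into reflections have length $r$. We count them with weights:
\[ \Red_k(w)=\sum_{\substack{\beta_1,\ldots,\beta_r>0\\ s_{\beta_1}\cdots s_{\beta_r}=w}}k_{\beta_1}\cdots k_{\beta_r}. \]
We call $w$ \emph{elliptic} if $r(w)=n$. The formal degree $d(X)$ of a discrete series $X$ is the constant in its Schur orthogonality relations (Proposition \ref{schur}).

\begin{theorem}[Theorem \ref{main}]\label{intro1}
Let $X$ be a discrete series of $\HH$, and let $\chi_X$ be its character. Then
\[ d(X)=\frac{(-1)^n}{n!\,|W|}\sum_{w\ \mathrm{elliptic}}\Red_k(w)\,\xi_1(w)\cdots\xi_n(w)\,\det(1-w)^{1/2}\,\chi_X(w). \]
\end{theorem}

This gives all the point masses of Heckman and Opdam (Corollary \ref{yang}). In type $H_4$ we evaluate the sum in Theorem \ref{H4}.

The proof has two parts. We first show that $d(X)$ is the value of a heat trace on the Euler--Poincar\'e element of $X$. This part uses Chan's projective resolution and his vanishing theorem for extensions of discrete series \cite{Ch2}. The trace is a graded version of a contour integral of Opdam \cite{Op1}, whose spherical part occurs in \cite{HO}. The view of a formal degree as an index goes back to Atiyah--Schmid \cite{AS}; see \cite{COT} for graded Hecke algebras.

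We then identify the short time limit of the heat trace with a leading coefficient for the finite Iwahori--Hecke algebra with parameters $e^{\eps k_\alpha}$, and compute that coefficient. For $\chi\in\operatorname{Irr}W$, let $c_\chi(\eps)$ be its Schur element, and let $\omega_\chi$ be the scalar by which $\sum_{\alpha>0}k_\alpha s_\alpha$ acts.

\begin{theorem}[Theorem \ref{product}]\label{intro2}
For every $w\in W$ and $\xi\in\CC$, with $r=r(w)$,
\[ \sum_{\chi\in\operatorname{Irr}W}\frac{\chi(w)\,e^{\eps\xi\omega_\chi}}{c_\chi(\eps)}=\eps^r\,\frac{\Red_k(w)}{r!}\prod_{j=1}^r\bigl(\xi-\xi_j(w)\bigr)+O(\eps^{r+1}). \]
\end{theorem}

For Coxeter elements and equal parameters, sums of this kind are known to produce rational Catalan numbers \cite{GLTW}.

\subsection{}
Section \ref{prelim} fixes notation. Section \ref{sectrace} constructs the trace and proves an inversion formula. Section \ref{secindex} expresses formal degrees through the trace and computes its short time asymptotics. Section \ref{secfinite} proves the two theorems above. Section \ref{secappl} treats Yang's system and type $H_4$.

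\section{Preliminaries}\label{prelim}

\subsection{Root systems and graded Hecke algebras}
Let $V$ be a Euclidean space of dimension $n$, spanned by a finite root system $R$ with $(\alpha,\alpha)=2$ for all $\alpha\in R$. We do not assume that $R$ is crystallographic. Fix positive roots $R^+$ and simple roots $\Pi$. Let $C$ be the closed dominant chamber, $w_0$ the longest element of $W$, and $\iota=-w_0$. Let $k:R\to\mathbb R$ be $W$-invariant. Other choices of root lengths amount to rescaling $k$.

Identify $S=S(V_\CC)$ with the polynomial functions on $V_\CC$, using the bilinear extension of the inner product.

\begin{definition}[\cite{Lu}]
The algebra $\HH$ is generated by $S$ and the group algebra $\bigoplus_w\CC t_w$, subject to
\begin{equation}\label{cross}
t_sf-s(f)t_s=k_\alpha\,\frac{f-s(f)}{\alpha}\qquad(f\in S,\ \alpha\in\Pi,\ s=s_\alpha).
\end{equation}
A \emph{discrete series} is an irreducible $\HH$-module whose $S$-weights $\lambda$ all satisfy $\operatorname{Re}(\lambda,x)<0$ for $x\in C\setminus\{0\}$.
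\end{definition}

The center of $\HH$ is $Z=S^W$, and it contains $\Omega(\lambda)=(\lambda,\lambda)$. For $y\in V$, put
\[ A(y)=\sum_{\alpha>0}k_\alpha(y,\alpha)t_{s_\alpha},\qquad \widetilde y=y-\tfrac12A(y). \]
Then $t_w\widetilde y=\widetilde{wy}\,t_w$ for all $w\in W$ \cite[Proposition 2.10]{BCT}.

\subsection{Analytic coefficients}
In (\ref{cross}) we may replace $S$ by the field $\mathcal M$ of meromorphic functions on $V_\CC$. The resulting algebra is $\mathcal M\rtimes W$, with
\begin{equation}\label{realize}
t_s=\frac{k_\alpha}{\alpha}+\sigma_s,\qquad \sigma_s=\Bigl(1-\frac{k_\alpha}{\alpha}\Bigr)s .
\end{equation}
Let $\He$ be the subalgebra of elements $\sum_wf_wt_w$ with $f_w$ entire of exponential type. It contains $e^x$ for $x\in V$. Let $\mathcal S$ be the span of the elements $he^{t\Omega}$ with $h\in\He$ and $t>0$, and let $\mathcal S_0\subset\mathcal S$ be the span of those with $h\in\HH$. These algebras act on every finite-dimensional $\HH$-module $X$, and we write $X(a)$ for the action of $a$.

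Let $\dagger$ be the conjugate-linear anti-automorphism of $\mathcal M\rtimes W$ with $f^\dagger(\lambda)=\overline{f(\iota\bar\lambda)}$ and $t_{s_\alpha}^\dagger=t_{s_{\iota\alpha}}$. Put $a^*=t_{w_0}a^\dagger t_{w_0}$, which extends the involution of \cite{BM}. Then
\[ t_w^*=t_{w^{-1}},\qquad \widetilde y^{\,*}=-\widetilde y,\qquad \Omega^*=\Omega,\qquad (e^x)^*=t_{w_0}e^{\iota x}t_{w_0}. \]

\subsection{Euler--Poincar\'e elements}
We use the following results, which hold for all finite Coxeter groups.

\begin{theorem}[{\cite[Sections 3, 7, 8]{Ch2}}]\label{chan}
\begin{enumerate}
\item Every $\HH$-module $X$ has a projective resolution with terms $\HH\otimes_{\CC[W]}(X\otimes\wedge^iV_\CC)$, $0\le i\le n$.
\item If $X,Y$ are discrete series, then $\Ext^i_\HH(X,Y)=0$ for $i>0$, and
\[ \frac1{|W|}\sum_{w\in W}\chi_X(w)\chi_Y(w)\det(1-w)=\dim\operatorname{Hom}_\HH(X,Y). \]
\end{enumerate}
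\end{theorem}

Recall that the characters of $W$ are real. For a discrete series $X$, put
\[ e_X=\frac1{|W|}\sum_{w\in W}\chi_X(w)\det(1-w)\,t_w . \]

\begin{lemma}\label{EP}
For any trace $T$ on $\HH$ and $z\in Z$, we have $T(ze_X)=X(z)\,T(e_X)$.
\end{lemma}

\begin{proof}
The trace $T$ extends to endomorphisms of finitely generated projective modules. On $\HH\otimes_{\CC[W]}U$, multiplication by $z$ has trace $|W|^{-1}\sum_w\chi_U(w)T(zt_w)$. Hence $T(ze_X)$ is the alternating trace of $z$ on the resolution in Theorem \ref{chan}(1). The chain maps $z$ and $X(z)\cdot\mathrm{id}$ lift the same endomorphism of $X$. So they are homotopic and have the same alternating trace.
\end{proof}

\section{The trace and the inversion formula}\label{sectrace}

In this section we define formal degrees and construct a positive trace on $\mathcal S_0$.

\subsection{Integration by parts}
Let $\mathbb G=W\times C\times W$, with the product $dg$ of counting measures and Lebesgue measure. We regard $g=(u,x,v)$ as the element $t_ue^xt_v\in\He$. The map $g\mapsto g^*=(v^{-1}w_0,\iota x,w_0u^{-1})$ preserves $dg$.

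Say that a linear functional $\ell$ on $\He$ has \emph{rate} $c$ if, for all $h,h'\in\HH$, the function $\ell(he^xh')$ is smooth in $x$, has derivative $\ell(hye^xh')$ in the direction $y$, and is $O(e^{c|x|})$ on $C$. A matrix coefficient of a finite-dimensional module has some finite rate. For a discrete series the rate can be taken negative.

\begin{lemma}\label{green}
Let $\ell,\ell'$ have rates $c,c'$ with $c+c'<0$. Then for $h\in\HH$,
\[ \int\ell(hg)\ell'(g^*)\,dg=\int\ell(g)\ell'(g^*h)\,dg,\qquad \int\ell(gh)\ell'(g^*)\,dg=\int\ell(g)\ell'(hg^*)\,dg. \]
\end{lemma}

\begin{proof}
The second identity follows from the first by $g\mapsto g^*$. The first is clear for $h=t_w$, so it suffices to treat $h=\widetilde y$. Write $g_u=t_ue^xt_v$ and $z=u^{-1}y$. Since $\widetilde z=z-\frac12A(z)=-z^*+\frac12A(z)$, we have
\[ \widetilde yg_u\otimes g_u^*-g_u\otimes g_u^*\widetilde y=\partial_z(g_u\otimes g_u^*)-\frac12\sum_{\alpha>0}k_\alpha(u^{-1}y,\alpha)\bigl(g_{us_\alpha}\otimes g_u^*+g_u\otimes g_{us_\alpha}^*\bigr). \]
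The term of index $\alpha$ changes sign under $u\mapsto us_\alpha$, so it disappears in the sum over $u$. Apply $\ell\otimes\ell'$ and integrate the first term over $C$. The wall of $\alpha\in\Pi$ contributes the integral of a constant multiple of $(u^{-1}y,\alpha)\ell(g)\ell'(g^*)$. On this wall $e^x$ commutes with $t_{s_\alpha}$. So the substitution $(u,v)\mapsto(us_\alpha,s_\alpha v)$ fixes $g$ and reverses the sign, and the boundary terms cancel.
\end{proof}

\subsection{Formal degrees}
For Weyl groups the unitarity in the next statement is known through affine Hecke algebras \cite{So}.

\begin{proposition}\label{schur}
Every discrete series $X$ is $*$-unitary. There is a constant $d(X)>0$, the \emph{formal degree}, such that
\[ \int X(g)MX(g^*)\,dg=\frac{\tr M}{d(X)}\,\mathrm{id}\qquad(M\in\operatorname{End}X). \]
For any discrete series $Y$, the integral $\int\chi_Y(g^*)X(g)\,dg$ equals $d(X)^{-1}\mathrm{id}$ if $Y\cong X$, and is $0$ otherwise.
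\end{proposition}

\begin{proof}
Fix a nonzero linear form $f$ on $X$, and put $\langle a,b\rangle=\int f(X(g)a)\overline{f(X(g)b)}\,dg$. This form is $*$-invariant by Lemma \ref{green}. If $\langle a,a\rangle=0$, then differentiation in $x$ gives $f(\HH a)=0$, so $a=0$.

By Lemma \ref{green}, $\int X(g)MY(g^*)\,dg$ is an $\HH$-map for every linear map $M:Y\to X$. Hence it vanishes if $Y\not\cong X$, and it is a scalar $c(M)$ if $Y=X$. The second identity of the lemma gives $c(X(h)M)=c(MX(h))$, so $c$ is a multiple of $\tr$. Unitarity gives $c(\mathrm{id})>0$. The last assertion follows by taking $M$ of rank one and summing over a basis.
\end{proof}

\subsection{The trace}
For $a\in\mathcal M\rtimes W$, let $E(a)\in\mathcal M$ be the coefficient of $1\in W$. Put $\mu=\prod_{\alpha>0}\alpha^2/(\alpha^2-k_\alpha^2)$. Choose $\lambda_0\in V$ with $(\lambda_0,\alpha)<-|k_\alpha|$ for all $\alpha>0$, and define
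\begin{equation}\label{tau}
\tau(a)=(2\pi)^{-n}\int_V\bigl(E(a)\mu\bigr)(\lambda_0+iy)\,dy\qquad(a\in\mathcal S).
\end{equation}
The poles of $E(a)$ lie on root hyperplanes, so $\tau$ is independent of $\lambda_0$. We have $E(e^xa)=e^xE(a)$. Moving $\lambda_0$ deep into $-C$ therefore gives
\begin{equation}\label{decay}
\tau(e^xa)=O(e^{-N|x|})\quad\text{on $C$, for every $N$.}
\end{equation}

\begin{lemma}\label{trace}
For $a\in\mathcal S$ and $h\in\He$, we have $\tau(ha)=\tau(ah)$ and $\tau(a^*)=\overline{\tau(a)}$.
\end{lemma}

\begin{proof}
Since $E(fa)=E(af)$ for $f\in\mathcal M$, we may take $h=t_s$ with $s=s_\alpha$ simple. Put
\[ \sigma_w=\prod_{\beta>0,\ w^{-1}\beta<0}(1-k_\beta/\beta)\cdot w .\]
Then $\sigma_s\sigma_w$ equals $\sigma_{sw}$ or $(1-k_\alpha^2/\alpha^2)\sigma_{sw}$. Hence, by (\ref{realize}), $a=\sum_wb_w\sigma_w$, where the $b_w$ have poles only on hyperplanes $\beta=0$ with $k_\beta\neq0$. With $b=b_s$, we find
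\[ E(t_sa-at_s)\,\mu=(s(b)-b)\,\mu',\qquad \mu'=\prod_{\beta>0,\ \beta\ne\alpha}\frac{\beta^2}{\beta^2-k_\beta^2}. \]

We claim that $b$ has no pole along $\alpha=0$. We may assume $k_\alpha\ne0$. Write $a=\sum_wf_ww$. As an operator on $\mathcal M$, it preserves entire functions. Take a point $\lambda$ with stabilizer $\{1,s\}$. Apply $a$ to polynomials that agree to high order with $1$ or with $\alpha$ at $\lambda$, and vanish to high order on the rest of $W\lambda$. It follows that $f_1+f_s$ and $\alpha(f_1-f_s)$ are holomorphic at $\lambda$. So is $b=\alpha f_s/(\alpha-k_\alpha)$, as claimed.

Since $s$ permutes $R^+\setminus\{\alpha\}$, the function $\mu'$ is $s$-invariant, and $b\mu'$ is holomorphic with Gaussian decay on the tube over the segment $[\lambda_0,s\lambda_0]$. By Cauchy's theorem, $b\mu'$ and $s(b)\mu'$ have the same integral over $\lambda_0+iV$. This proves the first identity.

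It follows that $\tau(a^*)=\tau(a^\dagger)$. As $\sigma_{s_\alpha}^\dagger=\sigma_{s_{\iota\alpha}}$, we have $E(a^\dagger)\mu=(E(a)\mu)^\dagger$. The point $\iota\lambda_0$ is also an allowed base point, so $\tau(a^\dagger)=\overline{\tau(a)}$.
\end{proof}

By (\ref{decay}), for $a\in\mathcal S$ the functional $\tau(a\,\cdot)$ has every rate.

\subsection{Subwords}\label{subwords}
Let $w=s_m\cdots s_1$ be any word in the simple reflections. Write $s_i=s_{\alpha_i}$ and $k_i=k_{\alpha_i}$. For $D\subset\{1,\ldots,m\}$, let $w_D$ be the product with the letters in $D$ omitted, and let $w_{D,i}$ be the same product formed from $s_{i-1}\cdots s_1$. Put
\[ \gamma_i^D=w_{D,i}^{-1}\alpha_i,\qquad k^D=\prod_{i\in D}k_i .\]
Expanding (\ref{realize}) gives
\begin{equation}\label{expand}
E(t_w)=\sum_{D:\,w_D=1}\ \prod_{i\in D}\frac{k_i}{\gamma_i^D}\prod_{i\notin D}\Bigl(1+\frac{k_i}{\gamma_i^D}\Bigr).
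\end{equation}
For $0<t\le1$, a change of variables gives
\begin{equation}\label{scale}
t^{n/2}\tau\bigl(e^{t\Omega}e^{\sqrt t\,x}t_w\bigr)=(2\pi)^{-n}\int_Ve^{(\lambda,\lambda)+(x,\lambda)}\bigl(E(t_w)\mu\bigr)(\lambda/\sqrt t)\,dy,\quad\lambda=\lambda_0+iy .
\end{equation}
In $E(t_w)\mu$, replacing $\lambda$ by $\lambda/\sqrt t$ is the same as replacing $k$ by $\sqrt t\,k$. So as $t\to0$, (\ref{scale}) tends to $\delta_{w,1}(4\pi)^{-n/2}e^{-|x|^2/4}$. For each $N$ it is $O(e^{-N|x|})$ on $C$, uniformly in $t$.

\subsection{Inversion}
For $a\in\mathcal S_0$, put $\widehat a(g)=\tau(ag^*)$.

\begin{proposition}\label{inversion}
Let $\ell$ be a matrix coefficient of a finite-dimensional module, or $\ell=\tau(b\,\cdot)$ with $b\in\mathcal S$. Then
\[ \ell(a)=\int\widehat a(g)\,\ell(g)\,dg\qquad(a\in\mathcal S_0). \]
In particular, $\tau(ab^*)=\int\widehat a\,\overline{\widehat b}\,dg$ for $a,b\in\mathcal S_0$.
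\end{proposition}

\begin{proof}
For $0<s\le t$, let $I(s)=\int\ell(e^{(t-s)\Omega}g)\,\tau(e^{s\Omega}g^*)\,dg$. Lemma \ref{green} with $h=\Omega$ gives $I'(s)=0$. For $g=(u,x,v)$ we have
\[ \tau(e^{s\Omega}g^*)=\tau\bigl(e^{s\Omega}e^{\iota x}t_{w_0u^{-1}v^{-1}w_0}\bigr). \]
Rescale $x$ by $\sqrt s$ and let $s\to0$, using (\ref{scale}) and dominated convergence. Only the $|W|$ terms with $v=u^{-1}$ survive, and each tends to $\ell(e^{t\Omega})/|W|$. Hence $I(t)=\ell(e^{t\Omega})$, which is the assertion for $a=e^{t\Omega}$. For $a=he^{t\Omega}$, apply this to $\ell(h\,\cdot)$ and use Lemma \ref{green}. The last statement is the case $\ell=\tau(b^*\cdot)$.
\end{proof}

\section{Formal degrees as indices}\label{secindex}

This section reduces the computation of $d(X)$ to a sum of solid angles.

\subsection{The index formula}

\begin{theorem}\label{index}
For a discrete series $X$ and any $t>0$,
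\[ \tau(e^{t\Omega}e_X)=e^{tX(\Omega)}d(X). \]
\end{theorem}

\begin{proof}
Each $\tau(e^{t\Omega}\cdot)$ is a trace on $\HH$, so Lemma \ref{EP} gives
\begin{equation}\label{eigen}
\tau(ze^{t\Omega}e_X)=X(z)\,\tau(e^{t\Omega}e_X)\qquad(z\in Z).
\end{equation}
Taking $z=\Omega$ shows that $e^{-tX(\Omega)}\tau(e^{t\Omega}e_X)$ is constant. So we may assume $t=2$.

\smallskip\noindent\textbf{Step 1: Localize at the central character.}
By Proposition \ref{inversion}, $\langle a,b\rangle=\tau(ab^*)$ is a positive semidefinite form on $\mathcal S_0$. Let $\mathfrak m\subset Z$ be the annihilator of $X$. It is $*$-stable because $X$ is unitary, so it has finitely many self-adjoint generators $z_i$. Put $Q=e^\Omega\sum_iz_i^2$, and let $M$ be the maximum of $|Q|$ on $\lambda_0+iV$.

Multiplication by $Q$ is a positive symmetric operator on $\mathcal S_0$, and $\langle Q^ja,a\rangle=O(M^j)$ by (\ref{tau}). Iterating the Cauchy--Schwarz inequality gives
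\[ \langle Qa,a\rangle\le\langle a,a\rangle^{1-2^{-j}}\langle Q^{2^j}a,a\rangle^{2^{-j}}, \]
so $0\le Q\le M$. Put $F=1-Q/M$. On the completion of $\mathcal S_0$, the powers $F^j$ converge strongly to the projection onto $\ker Q$. In particular
\begin{equation}\label{kill}
\sum_i\|z_iF^je^{\Omega}\|^2=\langle QF^je^{\Omega/2},F^je^{\Omega/2}\rangle\longrightarrow0 .
\end{equation}

For $b\in\He$, Proposition \ref{inversion} gives
\[ \tau(F^je^{2\Omega}b)=\int\widehat{F^je^\Omega}(g)\,\tau(ge^\Omega b)\,dg .\]
The first factor converges in $L^2(\mathbb G)$ and the second lies in $L^2(\mathbb G)$. So the limit
\[ \tau_X(b)=\lim_j\tau(F^je^{2\Omega}b) \]
exists. It is a trace on $\He$, and it is positive on $\HH$. The same computation with $z_iF^je^\Omega$, together with (\ref{kill}), shows that $\tau_X$ vanishes on $\mathfrak m\He$.

The ideal $\mathfrak mS$ has finite codimension, so it contains a nonzero polynomial in each single coordinate. Division with remainder by these polynomials preserves exponential type. Hence $\He=\HH+\mathfrak m\He$. A positive trace on the finite-dimensional $*$-algebra $\HH/\mathfrak m\HH$ is a nonnegative combination of irreducible characters. Therefore, on $\He$,
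\[ \tau_X=\sum_Ym_Y\chi_Y,\qquad m_Y\ge0, \]
where $Y$ runs over the irreducible modules killed by $\mathfrak m$.

\smallskip\noindent\textbf{Step 2: Identify the coefficients.}
For $h\in\HH$, the transforms of $F^jhe^{2\Omega}$ converge in $L^2(\mathbb G)$, and they converge pointwise to $\tau_X(hg^*)$. By varying $h$, we see that all matrix coefficients of $Y$ are square integrable when $m_Y>0$. Then $e^{(\lambda,x)}\in L^2(C)$ for each weight $\lambda$ of $Y$, so $Y$ is a discrete series.

Now apply Proposition \ref{inversion} to $a=F^je^{2\Omega}$ and the matrix coefficients of $X$. We have $X(F)=1$. Letting $j\to\infty$ and using Proposition \ref{schur}, we get
\[ e^{2X(\Omega)}\,\mathrm{id}=\int\tau_X(g^*)X(g)\,dg=\frac{m_X}{d(X)}\,\mathrm{id}. \]

\smallskip\noindent\textbf{Step 3: Evaluate on $e_X$.}
By (\ref{eigen}), $\tau(F^je^{2\Omega}e_X)=\tau(e^{2\Omega}e_X)$ for all $j$. Hence, by Theorem \ref{chan}(2),
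\[ \tau(e^{2\Omega}e_X)=\sum_Ym_Y\chi_Y(e_X)=m_X=e^{2X(\Omega)}d(X).\qedhere \]
\end{proof}

\subsection{Short time asymptotics}
We keep the notation of Section \ref{subwords}. If $D=\{i_1<\cdots<i_p\}$, then
\begin{equation}\label{factor}
w=w_D\,s_{\gamma^D_{i_p}}\cdots s_{\gamma^D_{i_1}} .
\end{equation}
So $|r(w)-r(w_D)|\le|D|$. Call $D$ \emph{minimal} if $w_D=1$ and $|D|=r(w)$. In this case the roots $\gamma^D_i$, $i\in D$, form a basis of $\Fix(w)^\perp$.

Write $\gamma_i^D=\epsilon_i|\gamma_i^D|$ with $\epsilon_i=\pm1$ and $|\gamma_i^D|\in R^+$. For $F\subset D$, let $\beta_D(F)$ be the solid angle of the cone spanned by the $|\gamma_i^D|$, $i\in F$. Solid angles are always taken as fractions of the linear span. Define
\begin{equation}\label{phi}
\varphi(w)=\sum_{D\ \mathrm{minimal}}k^D\beta_D(D)\prod_{i\in D}(-\epsilon_i).
\end{equation}
Let $\Delta(w)$ be the determinant of $1-w$ on $\Fix(w)^\perp$.

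\begin{proposition}\label{heat}
For $w\in W$ and $r=r(w)$,
\[ \lim_{t\to0}\,(4\pi t)^{(n-r)/2}\,\tau(e^{t\Omega}t_w)=\Delta(w)^{-1/2}\varphi(w). \]
In particular, $\varphi(w)$ is independent of the chosen word, and $\varphi$ is a class function.
\end{proposition}

\begin{proof}
By (\ref{expand}) and (\ref{scale}), only minimal $D$ contribute to the limit, and $D$ contributes
\[ (4\pi)^{(n-r)/2}k^D\,(2\pi)^{-n}\int_V\frac{e^{(\lambda,\lambda)}}{\prod_{i\in D}(\gamma_i^D,\lambda)}\,dy .\]
On the contour, $(\gamma_i^D,\lambda)^{-1}=-\epsilon_i\int_0^\infty e^{s(|\gamma_i^D|,\lambda)}ds$. Also
\[ (2\pi)^{-n}\int_V e^{(\lambda,\lambda)+(x,\lambda)}dy=(4\pi)^{-n/2}e^{-|x|^2/4}. \]
So the contribution equals $k^D\beta_D(D)\prod_i(-\epsilon_i)\,(\det G)^{-1/2}$, where $G$ is the Gram matrix of the $\gamma_i^D$.

It remains to show $\det G=\Delta(w)$. Write $w=s_{\gamma_r}\cdots s_{\gamma_1}$ as in (\ref{factor}). Then $(1-w)y=\sum_pc_p\gamma_p$, with $c_p=(y,\gamma_p)-\sum_{q<p}c_q(\gamma_q,\gamma_p)$. So in the basis $(\gamma_p)$, the matrix of $1-w$ is a unitriangular matrix times $G$.
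\end{proof}

\section{The finite Hecke algebra and the product formula}\label{secfinite}

We now evaluate $\varphi$, by recognizing it in the canonical trace of the finite Hecke algebra.

\subsection{Deformation of class functions}
Let $\mathcal H$ be the Iwahori--Hecke algebra of $W$ over $\CC[[\eps]]$, with basis $T_w$ and relations
\[ T_s^2=1+p_sT_s,\qquad p_s=2\sinh(\eps k_\alpha/2)\quad(s=s_\alpha). \]
We refer to \cite{GP} for its basic properties. Since $\mathcal H/\eps\mathcal H=\CC[W]$ is split semisimple, $\mathcal H$ is a product of matrix algebras over $\CC[[\eps]]$, and each $W$-module lifts uniquely up to isomorphism.

Let $\chi^\sharp$ be the character of the lift of $\chi$, and extend $\psi\mapsto\psi^\sharp$ linearly to class functions with values in $\CC[[\eps]]$. This map is a bijection onto the traces of $\mathcal H$. It commutes with parabolic induction, and $\psi^\sharp(T_w)\equiv\psi(w)\bmod\eps$. The Schur elements are defined by the condition that
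\[ \nu=\sum_\chi\chi/c_\chi(\eps)\qquad\text{satisfies}\qquad\nu^\sharp(T_w)=\delta_{w,1}. \]

Fix a reduced word for $w$. For a set $D'$ of positions, let $\rho(D')$ be the fraction of the space $\Fix(w_{D'})$ on which $(\gamma_i^{D'},y)<0$ for all $i\in D'$.

\begin{lemma}\label{induce}
Let $\psi$ be a complex class function supported on $\{u:r(u)=j\}$, where $j\le r=r(w)$. Then
\[ \psi^\sharp(T_w)=\eps^{r-j}\sum_{|D'|=r-j}k^{D'}\psi(w_{D'})\rho(D')+O(\eps^{r-j+1}). \]
\end{lemma}

\begin{proof}
For $J\subset\Pi$, let $C_J$ be the face of $C$ with stabilizer $W_J$. Let $a_J$ be its solid angle and $y_J$ a point in its relative interior. If $r(u)=j$, then the faces $xC_J$ with $|J|=j$ that are fixed by $u$ tile $\Fix(u)$. Hence
\[ \psi=\sum_{|J|=j}a_J\Ind_{W_J}^W(\psi|_{W_J}). \]

Write $\mathcal H=\bigoplus_xT_x\mathcal H_J$, where $x$ runs over the minimal coset representatives. By Deodhar's lemma, for a simple reflection $s=s_\alpha$,
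\[ T_sT_x=\begin{cases}T_{sx}&\text{if }(\alpha,xy_J)>0,\\ T_{sx}+p_sT_x&\text{if }(\alpha,xy_J)<0,\\ T_xT_{x^{-1}sx}&\text{if }(\alpha,xy_J)=0,\end{cases} \]
and in the last case $x^{-1}sx$ is a simple reflection of $W_J$. So $T_wT_x$ is a sum over the sets $D'$ such that $(\gamma_i^{D'},xy_J)<0$ for all $i\in D'$. The term of $D'$ is $\prod_{i\in D'}p_{s_i}\cdot T_{x'}h$, where $w_{D'}x=x'v$ with $x'$ minimal and $v\in W_J$, and where $h\in\mathcal H_J$ is congruent to $T_v$ modulo $\eps$.

Only terms with $x'=x$ contribute to the induced trace. For these, $w_{D'}$ fixes $xC_J$, so $r(w_{D'})\le j$ and $|D'|\ge r-j$. The terms with $|D'|=r-j$ contribute $\eps^{r-j}k^{D'}\psi(w_{D'})$ to leading order. Summing over the faces $xC_J$ with weights $a_J$ produces the factor $\rho(D')$.
\end{proof}

\subsection{Comparison of the two traces}
We need McMullen's angle-sum relation \cite{Mc}. For a nonzero pointed polyhedral cone $K$,
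\begin{equation}\label{mcmullen}
\sum_{F}(-1)^{\dim F}\beta(F)\,\gamma(F,K)=0 .
\end{equation}
Here $F$ runs over the faces of $K$, $\beta(F)$ is the solid angle of $F$, and $\gamma(F,K)$ is the solid angle of the normal cone of $K$ at $F$.

\begin{proposition}\label{compare}
For all $w\in W$, we have $\nu(w)=\eps^{r(w)}\varphi(w)+O(\eps^{r(w)+1})$.
\end{proposition}

\begin{proof}
Put $\varphi_\eps(u)=\eps^{r(u)}\varphi(u)$. We first show that
\begin{equation}\label{approx}
\varphi_\eps^\sharp(T_w)=\delta_{w,1}+O(\eps^{r(w)+1}).
\end{equation}
This is clear for $w=1$. Let $w\ne1$ and $r=r(w)$. By Lemma \ref{induce}, $\varphi_\eps^\sharp(T_w)=O(\eps^r)$, and the coefficient of $\eps^r$ is
\[ \sum_{|D'|+r(w_{D'})=r}k^{D'}\varphi(w_{D'})\rho(D'). \]
Expand $\varphi(w_{D'})$ by (\ref{phi}), using the subword that defines $w_{D'}$. The coefficient becomes
\begin{equation}\label{double}
\sum_{D\ \mathrm{minimal}}k^D\sum_{F\subset D}\beta_D(F)\,\rho(D\setminus F)\prod_{i\in F}(-\epsilon_i).
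\end{equation}

Fix $D$ and $F$. Put $D'=D\setminus F$ and $\gamma_i=\gamma_i^D$, and let $L$ be the subspace orthogonal to the $\gamma_i$ with $i\in F$. For $y\in L$ and $i\in F$, the reflection $s_i$ fixes $w_{D,i}y$. By induction on $i$, it follows that $w_{D',i}y=w_{D,i}y$ for all $i$, and that $w_{D'}y=y$. Comparing dimensions gives $L=\Fix(w_{D'})$. So $\rho(D')$ is the fraction of $L$ on which $(\gamma_i,y)<0$ for all $i\in D'$.

For $i\in D'$ and almost all $y\in L$,
\[ \mathbf 1_{(\gamma_i,y)<0}=\mathbf 1_{\epsilon_i=-1}+\epsilon_i\mathbf 1_{(|\gamma_i|,y)<0}. \]
Multiply these out. The inner sum in (\ref{double}) becomes a sum over the subsets $B\subset D$ that contain every $i$ with $\epsilon_i=1$. The term of $B$ is $\prod_{i\in B}\epsilon_i$ times the left side of (\ref{mcmullen}) for the simplicial cone spanned by the $|\gamma_i|$, $i\in B$. Since the word is reduced, $\epsilon_i=1$ for the smallest $i\in D$. So $B$ is never empty, and every term vanishes. This proves (\ref{approx}).

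Now put $\eta=\nu-\varphi_\eps$, so that $\eta^\sharp(T_w)=O(\eps^{r(w)+1})$ for all $w$. Let $e$ be the minimum of $\operatorname{ord}_\eps\eta(w)-r(w)$, and suppose $e\le0$. Choose $w$ attaining $e$ with $r(w)$ as small as possible. Split $\eta$ into parts according to the value $j$ of $r$. In $\eta^\sharp(T_w)$, the parts with $j<r(w)$ have order greater than $r(w)+e$ by Lemma \ref{induce}. The parts with $j>r(w)$ have order at least $j+e$. The remaining part has order exactly $r(w)+e$. This is a contradiction, so $e\ge1$.
\end{proof}

\subsection{A vanishing lemma}
Put $\kappa=\sum_{\alpha>0}k_\alpha s_\alpha\in\CC[W]$, and extend $\nu$ linearly. The left side of Theorem \ref{intro2} is then $\nu(we^{\eps\xi\kappa})$.

The element $T_{w_0}^2$ is central and is congruent to $1$ modulo $\eps$. On the lift of $\chi$, the determinant of $T_{s_\alpha}$ is $\pm e^{\eps k_\alpha\chi(s_\alpha)/2}$. So $T_{w_0}^2$ acts by $e^{\eps\omega_\chi}$, which is Springer's formula \cite[Section 9.2]{GP}.

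Step 1 of the next proof is the geometric argument of He and Nie \cite{HN}. For regular elements the identity it proves is due to Brou\'e and Michel \cite{BrM}.

\begin{lemma}\label{vanish}
If $0<\xi\le\frac12$ and $e^{2\pi i\xi}$ is an eigenvalue of $w$, then $\nu(we^{\eps\xi\kappa})=0$.
\end{lemma}

\begin{proof}
Let $d$ be the order of $w$, and put $a=d\xi\in\mathbb Z$. If $\xi<\frac12$, let $P\subset V$ be a plane on which $w$ is a rotation by $2\pi\xi$. If $\xi=\frac12$, let $P$ be a line on which $w=-1$. Choose $y\in P$ orthogonal only to those roots that are orthogonal to $P$. After conjugating $w$, we may assume $y\in C$. Those roots then form a standard parabolic subsystem $R_J$, which $w$ preserves.

Write $w=w'v$ with $v\in W_J$ and $w'R_J^+=R_J^+$. Then $w'$ agrees with $w$ on $P$, so $w'\ne1$. Moreover $T_w=T_{w'}T_v$, and $T_{w'}$ normalizes $\mathcal H_J$. Let $w_J$ be the longest element of $W_J$.

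\smallskip\noindent\textbf{Step 1: $T_{w'}^d=(T_{w_0}^2T_{w_J}^{-2})^a$.}
Note that $T_{w_Jw_0}T_{w_0w_J}=T_{w_0}^2T_{w_J}^{-2}$. Also, $w_Jw_0C$ is the chamber containing $-y$ on which $R_J^+$ is nonnegative. If $\xi=\frac12$, this forces $w'=w_Jw_0=w'^{-1}$, and the claim follows.

Let $\xi<\frac12$. Let $y(\vartheta)$ be the rotation of $y$ by $\vartheta$ in $P$, so that $w'y(\vartheta)=y(\vartheta+2\pi\xi)$. Consider the values of $\vartheta$ for which no root outside $R_J$ is orthogonal to $y(\vartheta)$. These include all multiples of $\pi$ and of $2\pi\xi$. For such $\vartheta$, let $u_\vartheta C$ be the chamber containing $y(\vartheta)$ on which $R_J^+$ is nonnegative, and put $T(\vartheta,\vartheta')=T_{u_\vartheta^{-1}u_{\vartheta'}}$.

An arc of length at most $\pi$ between such points crosses each wall at most once. So lengths add, and $T(\vartheta,\vartheta'')=T(\vartheta,\vartheta')T(\vartheta',\vartheta'')$ whenever $\vartheta\le\vartheta'\le\vartheta''\le\vartheta+\pi$. Therefore the product of these elements along a subdivision of $[0,2\pi a]$ of mesh at most $\pi$ does not depend on the subdivision. Steps of length $2\pi\xi$ give $T_{w'}^d$, and steps of length $\pi$ give $(T_{w_Jw_0}T_{w_0w_J})^a$.

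\smallskip\noindent\textbf{Step 2: Lift $w$ to an element of finite order.}
By Step 1, $h=T_w^dT_{w_0}^{-2a}$ lies in $\mathcal H_J$. It commutes with $T_w$ and is congruent to $1$ modulo $\eps$. Using binomial series, put
\[ U=T_w\,h^{-1/d}\,(T_{w_0}^2)^{-\xi}. \]
Then $U^d=1$ and $U\equiv w\bmod\eps$. The trace of a matrix of finite order over $\CC[[\eps]]$ is constant, so $\chi^\sharp(U)=\chi(w)$ for all $\chi$. Hence
\[ \nu(we^{\eps\xi\kappa})=\nu^\sharp\bigl(U(T_{w_0}^2)^{\xi}\bigr)=\nu^\sharp(T_wh^{-1/d}). \]
The element $T_wh^{-1/d}$ is a combination of the $T_u$ with $u\in w'W_J$. This coset does not contain $1$, so the value is $0$.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{product}
For $w\in W$ and $r=r(w)$,
\[ \nu(we^{\eps\xi\kappa})=\eps^r\,\frac{\Red_k(w)}{r!}\prod_{j=1}^r\bigl(\xi-\xi_j(w)\bigr)+O(\eps^{r+1}). \]
In particular, $\varphi(w)=(-1)^r\Red_k(w)\,\xi_1(w)\cdots\xi_r(w)/r!$.
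\end{theorem}

\begin{proof}
Expand the exponential and use Proposition \ref{compare}. The left side equals $\eps^rP_w(\xi)+O(\eps^{r+1})$, where
\[ P_w(\xi)=\sum_{j=0}^r\frac{\xi^j}{j!}\sum_{\substack{\beta_1,\ldots,\beta_j>0\\ r(ws_{\beta_1}\cdots s_{\beta_j})=r-j}}k_{\beta_1}\cdots k_{\beta_j}\,\varphi(ws_{\beta_1}\cdots s_{\beta_j}). \]
The coefficient of $\xi^r$ is $\Red_k(w)/r!$. So it suffices to show that $\prod_j(\xi-\xi_j(w))$ divides $P_w$. We argue by induction on $r$, using
\begin{equation}\label{deriv}
P_w'=\sum_{\beta>0,\ r(ws_\beta)=r-1}k_\beta P_{ws_\beta}.
\end{equation}

The multiset of the $\xi_j(u)$ is stable under $\xi\mapsto1-\xi$ for every $u\in W$. So by induction and (\ref{deriv}), $P_w(1-\xi)-(-1)^rP_w(\xi)$ is constant. We evaluate it at $\xi=\frac12$. For even $r$ we get $0$. For odd $r$, the element $w$ has the eigenvalue $-1$, and we get $0$ by Lemma \ref{vanish}. This symmetry and Lemma \ref{vanish} show that $P_w$ vanishes at every $\xi_j(w)$.

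An eigenvalue of $w$ of multiplicity $m$ has multiplicity at least $m-1$ for each $ws_\beta$. By (\ref{deriv}) and induction, $P_w'$ vanishes to order at least $m-1$ at the corresponding point. So $P_w$ vanishes there to order at least $m$.
\end{proof}

\begin{theorem}\label{main}
Let $W$ be a finite Coxeter group of rank $n$, let $k$ be a real parameter function, and let $X$ be a discrete series of $\HH$. Then
\[ d(X)=\frac{(-1)^n}{n!\,|W|}\sum_{w\ \mathrm{elliptic}}\Red_k(w)\,\xi_1(w)\cdots\xi_n(w)\,\det(1-w)^{1/2}\,\chi_X(w). \]
\end{theorem}

\begin{proof}
The element $e_X$ is supported on elliptic elements. Let $t\to0$ in Theorem \ref{index}. By Proposition \ref{heat},
\[ d(X)=\frac1{|W|}\sum_{w\ \mathrm{elliptic}}\chi_X(w)\det(1-w)^{1/2}\varphi(w). \]
Now apply Theorem \ref{product}.
\end{proof}

\begin{example}
For positive $k$, the Steinberg module $\mathrm{St}$ is the character $t_s\mapsto-1$, $\alpha\mapsto-k_\alpha$ $(\alpha\in\Pi)$.
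\begin{enumerate}
\item In type $A_1$ the theorem gives $d(\mathrm{St})=k/(2\sqrt2)$. This agrees with the direct computation $d(\mathrm{St})^{-1}=4\int_0^\infty e^{-\sqrt2kx}dx$.
\item In type $B_2$ the two Coxeter elements have $\Red_k=4k_1k_2$, and $\Red_k(-1)=2k_1^2+2k_2^2$. We get $d(\mathrm{St})=(k_1+\sqrt2k_2)(k_2+\sqrt2k_1)/(16\sqrt2)$.
\end{enumerate}
\end{example}

\begin{remark}
Let $W$ be irreducible with Coxeter number $h$, let $c$ be a Coxeter element, and let $k=1$. By (\ref{phi}), $(-1)^n\varphi(c)$ is the solid angle of the cone spanned by $\Pi$. Since $\Red_1(c)=n!h^n/|W|$, Theorem \ref{product} recovers the value $\prod_i(d_i-1)/d_i$ found by De Concini and Procesi \cite{DP}, where the $d_i$ are the degrees of $W$.
\end{remark}

\section{Applications}\label{secappl}

\subsection{Yang's system}
The eigenfunctions of Yang's system \cite{HO} are the $W$-invariant functions $\Phi_\lambda$ on $V$ given on $C$ by
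\[ \Phi_\lambda(x)=\frac1{|W|}\sum_{w\in W}e^{(w\lambda,x)}\prod_{\alpha>0}\Bigl(1+\frac{k_\alpha}{(w\lambda,\alpha)}\Bigr), \]
and by continuity in $\lambda$ at singular points. Let $X_\lambda$ be the irreducible module with central character $W\lambda$ that has a nonzero $W$-fixed vector $a$. Then $\Phi_\lambda(x)=f(X_\lambda(e^x)a)$ on $C$, where $f$ is the $W$-invariant linear form with $f(a)=1$. The mass of the Plancherel measure at the orbit $W\lambda$ is $\|\Phi_\lambda\|_{L^2(V)}^{-2}$.

\begin{corollary}\label{yang}
If $\Phi_\lambda$ is square integrable, then
\[ \|\Phi_\lambda\|_{L^2(V)}^{-2}=\frac{(-1)^n}{n!}\sum_{w\ \mathrm{elliptic}}\Red_k(w)\,\xi_1(w)\cdots\xi_n(w)\,\det(1-w)^{1/2}\,\chi_{X_\lambda}(w), \]
whether $\lambda$ is regular or singular.
\end{corollary}

\begin{proof}
The vectors $a$ and $f$ generate $X_\lambda$ and its dual over $S$. So the exponents of the exponential polynomial $\Phi_\lambda|_C$ are exactly the weights of $X_\lambda$. Square integrability therefore makes $X_\lambda$ a discrete series. Proposition \ref{schur} gives $|W|\,\|\Phi_\lambda\|_{L^2(V)}^2=d(X_\lambda)^{-1}$, and we apply Theorem \ref{main}.
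\end{proof}

\subsection{Type $H_4$}
Let $\Gamma$ be the binary icosahedral group, viewed inside the unit quaternions. Its nine classes are distinguished by the angle $\vartheta_l$ with $\cos\vartheta_l=\operatorname{Re}l$. In degrees, the angles are $0,36,60,72,90,108,120,144,180$.

The irreducible characters of $\Gamma$ that are odd under $-1$ are $\mathbf2,\mathbf2',\mathbf4_s,\mathbf6$. The even ones are $\mathbf1,\mathbf3,\mathbf3',\mathbf4,\mathbf5$. Here $\mathbf2(l)=2\cos\vartheta_l$, $\mathbf 3=\operatorname{Sym}^2\mathbf2$, and a prime denotes the Galois conjugate.

The root system of type $H_4$ is $\sqrt2\,\Gamma$, and $|W|=14400$. The rotations in $W$ are the maps $[l,m]:x\mapsto lxm^{-1}$, with $(l,m)\in\Gamma\times\Gamma$ taken up to a common sign. The rotation angles of $[l,m]$ are $\vartheta_m\pm\vartheta_l$, so
\[ \det(1-[l,m])=(\mathbf2(l)-\mathbf2(m))^2. \]
The other elements of $W$ have a fixed vector. The next lemma is an instance of the description of elliptic characters by spin characters \cite{CT,Ch1,Ch2}.

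\begin{lemma}\label{pairs}
For each discrete series $X$ there is a unique pair of irreducible characters $(A,B)$ of $\Gamma$, with $A$ odd and $B$ even, such that
\[ \chi_X([l,m])\,(\mathbf2(l)-\mathbf2(m))=\pm\bigl(A(l)B(m)-B(l)A(m)\bigr). \]
Non-isomorphic discrete series give different pairs.
\end{lemma}

\begin{proof}
The left side is a virtual character of $\Gamma\times\Gamma$ which is odd under $(-1,-1)$. It is antisymmetric, because quaternion conjugation lies in $W$ and conjugates $[l,m]$ to $[m,l]$. By Theorem \ref{chan}(2), these virtual characters are pairwise orthogonal and have square norm $2$.
\end{proof}

For $k\neq0$ there are twenty discrete series \cite{CH}, so every pair occurs.

\begin{theorem}\label{H4}
In type $H_4$, the values of $14400\,d(X)/k^4$ are as follows.
\[ \renewcommand{\arraystretch}{1.7}
\begin{array}{c|cccc}
B\backslash A&\mathbf2&\mathbf2'&\mathbf4_s&\mathbf6\\ \hline
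\mathbf1&\frac{1064800+476193\sqrt5}{150}&\frac{1064800-476193\sqrt5}{150}&\frac{44}5&\frac1{10}\\
\mathbf3&\frac{7391\sqrt5+16515}{10}&\frac{\sqrt5}{50}&\frac{15210+6782\sqrt5}{25}&\frac{18495-8262\sqrt5}{25}\\
\mathbf3'&\frac{\sqrt5}{50}&\frac{7391\sqrt5-16515}{10}&\frac{15210-6782\sqrt5}{25}&\frac{18495+8262\sqrt5}{25}\\
\mathbf4&\frac{19682\sqrt5-44010}{25}&\frac{19682\sqrt5+44010}{25}&\frac{16}{15}&\frac{3596}5\\
\mathbf5&\frac{5+\sqrt5}2&\frac{5-\sqrt5}2&\frac{1640}3&\frac{385}2
\end{array} \]
\end{theorem}

\begin{proof}
We have $\Red_k=k^4\Red_1$ on elliptic elements. The numbers $\Red_1$ satisfy $\Red_1(w)=\sum\Red_1(ws)$, summed over the reflections $s$ with $r(ws)<r(w)$. A nontrivial rotation in a parabolic subgroup $I_2(p)$ has $\Red_1=p$.

An element of $W$ of determinant $-1$ is the direct sum of a plane reflection and a rotation by some angle $\vartheta$. For $\vartheta\ne0$ it is elliptic in a parabolic subgroup of rank three, and the recursion gives:
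\[ \begin{array}{c|cccccccc}
\vartheta&36&60&72&90&108&120&144&180\\ \hline
\text{type}&H_3&H_3&I_2(5)A_1&A_3&H_3&A_2A_1&I_2(5)A_1&H_3\\
\Red_1&50&54&15&16&50&9&15&30
\end{array} \]

The sixty reflections of $W$ are the maps $x\mapsto-q\bar xq$ with $q\in\Gamma/\{\pm1\}$. The product of $[l,m]$ with this reflection has the angle of $lqmq^{-1}\in\Gamma$. So $\Red_1([l,m])$ is read off from the class multiplication of $\Gamma$. For instance, if $(\vartheta_l,\vartheta_m)=(36,60)$, then the angles $36,60,72,90$ each occur fifteen times, and $\Red_1=15(50+54+15+16)=2025$. The twenty elliptic classes are:
\[ \begin{array}{c|r|r||c|r|r}
(\vartheta_l,\vartheta_m)&\text{size}&\Red_1&(\vartheta_l,\vartheta_m)&\text{size}&\Red_1\\ \hline
(0,36)&24&3000&(36,90)&720&1600\\
(0,60)&40&3240&(36,108)&288&775\\
(0,72)&24&900&(36,120)&480&1350\\
(0,90)&60&960&(36,144)&144&1000\\
(0,108)&24&3000&(60,72)&480&1350\\
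(0,120)&40&540&(60,90)&1200&1728\\
(0,144)&24&900&(60,108)&480&2025\\
(0,180)&1&1800&(60,120)&400&972\\
(36,60)&480&2025&(72,90)&720&1600\\
(36,72)&288&2250&(72,108)&144&1000
\end{array} \]

Put $\xi_\pm=(\vartheta_m\pm\vartheta_l)/360$. On the listed representatives $\mathbf2(l)>\mathbf2(m)$. Since $d(X)>0$, Theorem \ref{main} and Lemma \ref{pairs} give
\[ \frac{14400\,d(X)}{k^4}=\Bigl|\sum_{\text{classes}}\frac{\text{size}\cdot\Red_1}{24}\,\xi_+(1-\xi_+)\xi_-(1-\xi_-)\bigl(A(l)B(m)-B(l)A(m)\bigr)\Bigr|. \]
Substituting the character table of $\Gamma$ yields the stated values.
\end{proof}

\begin{remark}
For $k>0$, the pair $(\mathbf2,\mathbf1)$ is the Steinberg module. The table covers all discrete series. Only those with a $W$-fixed vector contribute to Yang's system, and for them the mass is $k^4$ times the tabulated value. We do not determine here which pairs these are; see \cite{HO,CH} for results on that question.
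\end{remark}

\end{document}
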